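# The remainder in Kac's formula and the audibility of boundary regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the remainder in Kac's three-term formula for the Dirichlet heat trace on planar domains with rough boundary. On a Lipschitz domain, the remainder at small time $t$ is positive and comparable to $t^{-1/2}$ times the length lost when the boundary is replaced by an inscribed polygon of mesh $\sqrt t$. For $C^1$ boundaries we find its exact asymptotics. The lower bound holds on every finitely connected domain of finite perimeter and has two inverse spectral consequences. A simply connected domain that is isospectral to a smooth one has a boundary with square integrable curvature. Moreover, there are non-circular domains that are determined by their spectrum among all bounded simply connected domains.

## 1 Introduction

This paper concerns the relation between the short-time behavior of the Dirichlet heat trace and the roughness of the boundary. We show that, in the plane, the error in the classical expansion measures this roughness precisely.

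Let $\Omega\subset\mathbb R^2$ be open and bounded, with Dirichlet eigenvalues $0<\lambda_1\le\lambda_2\le\dots$ and heat kernel $p_\Omega$. Its heat trace is
$$Z(t)=\sum_{k\ge1}e^{-t\lambda_k}=\int_\Omega p_\Omega(x,x;t)\,dx .$$
If $\Omega$ is connected and smooth, with perimeter $L$, boundary curvature $\kappa$ and $h$ holes, then as $t\to0$
$$Z(t)=\frac{|\Omega|}{4\pi t}-\frac{L}{8\sqrt{\pi t}}+\frac{1-h}{6}+\frac{\sqrt t}{256\sqrt\pi}\int_{\partial\Omega}\kappa^2\,ds+O(t).\tag{1.1}$$
The first three terms form Kac's formula [12], which was proved by McKean and Singer [15]. For the fourth term see [21, 22].

Much less is known for rough boundaries. The first two terms persist, with an error $o(t^{-1/2})$, for $C^1$ domains by Brossard and Carmona [6] and for Lipschitz domains by Brown [7]. Kersten [13] recently extended this to traces weighted by powers of the distance to the boundary. Frank and Larson [8] showed that no rate of convergence is valid for all Lipschitz domains. The error is $O(1)$ for $C^{1,1}$ boundaries [3]. For polygons, a corner of angle $\theta$ adds $(\pi-\theta)^2/(24\pi\theta)$ to the constant term [4].

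These results leave two questions. How large is the error on a given rough domain? And does a good expansion force the boundary to be regular? We answer both for the following class of domains.

**Definition 1.1.** A *drum* is a bounded connected open set $\Omega\subset\mathbb C$ whose complement in the Riemann sphere has finitely many components $C_0\ni\infty,C_1,\dots,C_h$, none of them a point. Let $\delta=\min_j\operatorname{diam}\partial C_j$. Let $\phi_j$ map the unit disc $\mathbb D$ conformally onto the complement of $C_j$, with $\phi_j(0)=\infty$ for $j\geq1$. The *perimeter* is
$$L=\sum_jL_j\in(0,\infty],\qquad L_j=\lim_{\varrho\to1}\operatorname{length}\phi_j(\varrho\mathbb T).$$

This is the usual length if the boundary consists of disjoint Jordan curves, while a slit is counted twice. If $L<\infty$, then $\phi_j|_{\mathbb T}$ is a closed rectifiable curve. We denote its $L_j$-periodic arclength parametrization by $\gamma_j$ and write $\tau=\gamma_j'$ for the unit tangent. We then define the *remainder* and the *length defect* by
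$$R(t)=Z(t)-\frac{|\Omega|}{4\pi t}+\frac{L}{8\sqrt{\pi t}}-\frac{1-h}{6},\qquad \ell(r)=\sum_j\int_0^{L_j}\Big(1-\frac{|\gamma_j(s+r)-\gamma_j(s)|}{r}\Big)ds .$$
Thus $\ell(r)$ is the average length lost when arcs of length $r$ are replaced by their chords.

A drum is *chord-arc* if its boundary consists of disjoint rectifiable Jordan curves on which the shorter arc between two points is at most a constant times the chord. Every connected bounded Lipschitz domain is of this kind. Our first main result is the following.

**Theorem 1.2.** *Let $\Omega$ be a drum.*

(a) *Whether or not $L$ is finite,*
$$\lim_{t\to0}\frac{|\Omega|-4\pi tZ(t)}{\sqrt t}=\frac{\sqrt\pi}{2}L .$$

(b) *There is an absolute constant $c>0$ such that, if $L<\infty$,*
$$R(t)\ge c\,\frac{\ell(\sqrt t)}{\sqrt t}>0\qquad\text{for }0<t\le c\,\delta^2 .$$

(c) *If $\Omega$ is chord-arc, then $R(t)\le C_\Omega\,\ell(\sqrt t)/\sqrt t$ for all small $t$.*

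**Remark 1.3.** For each planar Lipschitz domain, the theorem identifies the error in Brown's formula up to constants. By Lemma 2.1, $\ell$ is comparable to the square of the $L^2$ modulus of continuity of $\tau$. The constant in (c) has to depend on $\Omega$, as polygons with a very acute angle show.

**Remark 1.4.** Part (a) says that finiteness of the perimeter is audible. Part (b) says that Kac's formula is a strict lower bound for small $t$, with no regularity assumption.

When the tangent is continuous, we can replace the two-sided bound by an asymptotic formula. For $s>0$ put
$$\Lambda(s)=\frac s2\int_0^1\exp\Big(-\frac{s^2}{4u(1-u)}\Big)\frac{du}{u^2(1-u)^2}.$$

**Theorem 1.5.** *If $\Omega$ is a drum with $C^1$ boundary, then as $t\to0$*
$$R(t)=\frac{1+o(1)}{8\pi^2\sqrt t}\int_0^\infty \ell(s\sqrt t)\,s\,\Lambda(s)\,ds .$$
*In particular, if $\tau\in H^1$, then $R(t)\sim\frac{\sqrt t}{256\sqrt\pi}\int\kappa^2ds$.*

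**Remark 1.6.** For $p>0$, with $\mathrm B$ the Beta function,
$$\int_0^\infty s^p\Lambda(s)\,ds=2^p\,\Gamma(1+\tfrac p2)\,\mathrm B(\tfrac p2,\tfrac p2).\tag{1.2}$$
So whenever $\ell(r)\sim a\,r^{\beta}$, the next term in Kac's formula is an explicit multiple of $a\,t^{(\beta-1)/2}$. Our proof does not use (1.1), and the case $\beta=2$ gives a new derivation of its fourth term.

The proofs rest on an exact formula for $R(t)$. The quantity $4\pi tZ(t)$ is the expected measure of the set of positions in which a Brownian loop avoids $\Omega^c$. We compare the event that the loop meets $\Omega^c$ with the number of components in which its convex hull meets $\Omega^c$. Integral geometry evaluates the integral of the second quantity, and the result is exactly Kac's three terms. Up to an exponentially small correction, the remainder is therefore the integral of a nonnegative integer. We estimate this integer by studying how the boundary crosses the straight edges of the hull.

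The counting inequality behind this is the one used in Hadwiger's containment theorem, see [17]. For convex domains, the heat trace was related to the hull of the loop by Goldman [9]. An exact formula of a different kind, for the counting function, was recently found by Baur [1], building on Tang and Wang [23]. We do not use it.

We give three applications. The first characterizes the domains on which Kac's formula holds with a given accuracy.

**Corollary 1.7.** *Let $\Omega$ be a chord-arc drum. Then, as $t,r\to0$:*

(i) *$R(t)\to0$ if and only if $\|\tau(\cdot+r)-\tau\|_{2}=o(r^{1/2})$.*

(ii) *For $0<\alpha\le1$, $R(t)=O(t^{\alpha-1/2})$ if and only if $\|\tau(\cdot+r)-\tau\|_2=O(r^\alpha)$. For $\alpha=1$ this means $\kappa\in L^2$.*

(iii) *$\int_0^1|R(t)|\,dt/t<\infty$ if and only if $\tau\in H^{1/2}$.*

*The "only if" statements hold for every drum with $L<\infty$.*

**Remark 1.8.** By (i), Kac's formula holds for $C^{1,\alpha}$ boundaries with $\alpha>1/2$, and it holds for a convex domain exactly when there are no corners. The integral in (iii) is the one that enters the zeta-regularized determinant. Among chord-arc curves, $\tau\in H^{1/2}$ characterizes the Weil–Petersson class [5].

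The second application shows that regularity can be heard.

**Corollary 1.9.** *Let $\Omega_0$ be a drum with $h_0$ holes whose boundary is $C^1$ with $\kappa\in L^2$, for instance a smooth drum. Let $\Omega$ be any drum with the same Dirichlet spectrum. Then $\Omega$ has the same area and perimeter as $\Omega_0$, and $h\ge h_0$. If $h=h_0$, which is automatic when $\Omega$ is simply connected, then the boundary curves of $\Omega$ satisfy $\kappa\in L^2$. If these curves are moreover simple and disjoint, then $\int\kappa^2ds$ is the same for both drums.*

Lu and Rowlett [14] proved that corners are audible among simply connected piecewise smooth domains. Corollary 1.9 requires no regularity of $\Omega$. A related theorem for bounded potentials is due to Smith and Zworski [20].

**Corollary 1.10.** *There is a one-parameter family of pairwise non-similar, non-circular domains, each of which is determined up to congruence by its Dirichlet spectrum among all bounded simply connected planar domains.*

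The domains minimize the area for given length and given $\int\kappa^2$. The idea of using such extremal ovals is due to Watanabe [24], who proved spectral determination among smooth domains. The theorem of Hezari and Zelditch [11] on nearly circular ellipses also assumes smooth competitors. To our knowledge, the disc was the only domain known to be determined without such an assumption.

**Remark 1.11.** We do not know whether $\kappa\in L^2$ can be improved to $\kappa\in C^\infty$ in Corollary 1.9, or whether $h>h_0$ can occur. The positivity on which our method relies is specific to two dimensions.

### 1.1 Notation

We write $v\times w=v_1w_2-v_2w_1$, and $|B|$ denotes area or length according to the context. Boundary curves are oriented with the domain on the left. For a square $Q$, $kQ$ is the concentric square with $k$ times its side. We write $f\lesssim g$ if $f\le Cg$, and $f\asymp g$ if both $f\lesssim g$ and $g\lesssim f$.

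### 1.2 Structure of the paper

Section 2 contains the geometric tools, and Section 3 describes the convex hull of the Brownian loop. The exact formula is derived in Section 4. Section 5 estimates the contribution of a single loop, and Section 6 completes the proofs.

## 2 Geometric constructions

### 2.1 Approximation from inside

For $\varrho$ close to $1$, the set $\Omega_\varrho=\bigcap_j\phi_j(\varrho\mathbb D)$ is a smooth drum with $h$ holes, and it increases to $\Omega$ as $\varrho\to1$.

Suppose that $L<\infty$. Then $\phi_0'$ and $z^2\phi_j'$, $j\ge1$, belong to the Hardy space of exponent one. By the theorems of F. and M. Riesz [16, Chapter 6], each $\phi_j$ extends continuously to $\mathbb T$ and is absolutely continuous there. Furthermore, $\phi_j'(\varrho\zeta)$ converges almost everywhere and in $L^1(\mathbb T)$ to a function $\phi_j'(\zeta)$, which is nonzero almost everywhere and is the derivative of the boundary function. Hence the quantities $|\Omega|$, $L$, $\delta$ and $\ell(r)$ of $\Omega_\varrho$ converge to those of $\Omega$. By (3.1) below and monotone convergence, so does $Z(t)$.

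### 2.2 The length defect

**Lemma 2.1.** *Let $L<\infty$. With absolute constants:*

(a) *$\ell(r)\asymp\sup_{|u|\le r}\|\tau(\cdot+u)-\tau\|_2^2$, and $\ell(r)\lesssim\ell(sr)\lesssim s^2\ell(r)$ for $s\ge1$.*

(b) *$\ell(r)\gtrsim r^2/\operatorname{diam}\Omega$ for $r\le\operatorname{diam}\Omega$.*

(c) *If $\tau$ is continuous, then $\ell(sr)/\ell(r)\to1$ as $(s,r)\to(1,0)$. If $\tau\in H^1$, then $\ell(r)\sim\frac{r^2}{24}\int\kappa^2ds$.*

*Proof.* Let $m(x)=1-(\sin x/x)^2\asymp\min(1,x^2)$. By Parseval's identity,
$$\ell_2(r):=\sum_j\int_0^{L_j}\Big(1-\frac{|\gamma_j(s+r)-\gamma_j(s)|^2}{r^2}\Big)ds=\sum_jL_j\sum_{k\in\mathbb Z}m\Big(\frac{\pi kr}{L_j}\Big)|\hat\tau_j(k)|^2,\tag{2.1}$$
and clearly $\ell\le\ell_2\le2\ell$. The quantity $\|\tau(\cdot+u)-\tau\|_2^2$ is the same sum with multiplier $4\sin^2(\pi ku/L_j)$. This multiplier is $\lesssim m(\pi kr/L_j)$ for $|u|\le r$, and its mean over $u\in[0,r]$ is $\gtrsim m(\pi kr/L_j)$. This proves (a).

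Part (b) follows from (a) and $\ell(2\operatorname{diam}\Omega)\ge L/2\ge\operatorname{diam}\Omega$. If $\tau$ is continuous, then $\ell(r)\sim\ell_2(r)/2$. Now (c) follows from $|xm'(x)|\lesssim m(x)$ and from $m(x)\sim x^2/3$ at $0$. ∎

**Lemma 2.2.** *Let $\Omega$ be chord-arc. There are $\rho_0>0$ and $C_1\geq 40$ with the following property. Consider a grid of squares of side $\rho<\rho_0$. For each square $Q$ such that $5Q$ meets $\partial\Omega$, there are a boundary arc $I_Q\supset 5Q\cap\partial\Omega$ of length $C_1\rho$, centered at a point of $5Q$, and a value $v_Q$ of $\tau$ on $I_Q$, such that*
$$\mathcal E_Q:=\int_{I_Q}|\tau-v_Q|^2ds\qquad\text{satisfies}\qquad\sum_Q\mathcal E_Q\lesssim_\Omega\ell(\rho).$$

*Proof.* The arcs exist by the chord-arc condition, and they have bounded overlap. Choose $v_Q$ such that $\mathcal E_Q\le|I_Q|^{-1}\iint_{I_Q\times I_Q}|\tau(s)-\tau(s')|^2ds\,ds'$. Then sum over $Q$ and apply Lemma 2.1(a). ∎

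### 2.3 Integral geometry

In this subsection $\Omega$ is a $C^1$ drum. We refer to [17] for the classical formulas.

On rigid motions $gy=x+e^{i\theta}y$ we use the measure $dg=dx\,d\theta/2\pi$. A motion can also be described by the image $\vec l$ of a fixed oriented line and the position $z\in\vec l$ of the image of a fixed point of that line. Then $dg=d\vec l\,dz/2\pi$.

By Crofton's formula, $\int\#(l\cap\Gamma)\,dl=2|\Gamma|$ for an arc $\Gamma$, where $l$ runs over unoriented lines. Almost every line meets the chord of $\Gamma$ exactly when it meets $\Gamma$ an odd number of times. Therefore, for $r<\min_jL_j$,
$$r\,\ell(r)=\sum_j\int_0^{L_j}\!\!\int\Big\lfloor\tfrac12\#\big(l\cap\gamma_j[s,s+r]\big)\Big\rfloor\,dl\,ds.\tag{2.2}$$

Let $K$ be a convex body. For almost every $g$, the curves $g\partial K$ and $\partial\Omega$ meet in finitely many transversal *crossings*. Let $\sigma$ be the counterclockwise unit tangent of $g\partial K$. A crossing is an *entrance* of $g\partial K$ into $\Omega$ if $\tau\times\sigma>0$, and an *exit* otherwise. The area formula gives Poincaré's formula: for any bounded Borel function $F$ of the crossing,
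$$\int\sum_{\text{crossings}}F\,dg=\frac1{2\pi}\int_{\partial\Omega}\int_{\partial K}\int_0^{2\pi}F\,|\tau\times\sigma|\,d\theta\,du\,ds.\tag{2.3}$$

Given a unit vector $v$, we call a crossing *$v$-wrong* if $\tau\times\sigma$ and $v\times\sigma$ have opposite signs. If $\alpha$ is the angle between $\tau$ and $v$, then the integral of $|\tau\times\sigma|$ over the wrong directions is $2(1-\cos\alpha)=|\tau-v|^2$. Hence, for Borel sets $B\subset\partial K$ and $U\subset\mathbb R^2$,
$$\int\#\{v\text{-wrong crossings in }gB\cap U\}\,dg=\frac{|B|}{2\pi}\int_{\partial\Omega\cap U}|\tau-v|^2ds.\tag{2.4}$$

Let $2a(g)$ be the number of crossings and $n(g)$ the number of components of $gK\setminus\Omega$.

**Lemma 2.3.** *We have*
$$\int\big(1-n(g)+\mathbb 1\{\Omega\subset gK\}\big)\,dg=|\Omega|-\frac{L\,|\partial K|}{2\pi}+(1-h)|K|.$$

*Proof.* The Euler characteristic $\chi$ is additive, $\chi(gK)=1$ and $\chi(gK\cap\partial\Omega)=a$. Since $\Omega$ is connected, the complement of $gK\setminus\Omega$ has a bounded component only if $\Omega\subset gK$. Thus $\chi(gK\setminus\Omega)=n-\mathbb 1\{\Omega\subset gK\}$, and the integrand equals $\chi(gK\cap\overline\Omega)-a$. By (2.3), $\int a\,dg=L|\partial K|/\pi$. It remains to prove Blaschke's kinematic formula
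$$\int\chi(gK\cap\overline\Omega)\,dg=|\Omega|+\frac{L|\partial K|}{2\pi}+(1-h)|K|.$$
We recall the argument, since $\partial\Omega$ is only $C^1$.

By the Umlaufsatz, $2\pi\chi(gK\cap\overline\Omega)$ is the sum of three terms. The first is the turning of $g\partial K$ inside $\Omega$, which integrates to $2\pi|\Omega|$. The second is the sum of the angles between $\tau$ and $\sigma$ at the crossings, which integrates to $L|\partial K|$ by (2.3). The third is the turning of $\partial\Omega$ inside $gK$. If $\vartheta_j$ is a continuous argument of $\tau$ on $[0,L_j]$, this term equals
$$\sum_{\text{crossings}}\vartheta_j(s)\operatorname{sgn}(\tau\times\sigma)+\sum_j\big(\vartheta_j(L_j)-\vartheta_j(0)\big)\mathbb 1\{\gamma_j(0)\in gK\}.$$
The first sum integrates to $0$ by (2.3), and the second to $2\pi(1-h)|K|$. ∎

## 3 Brownian loop constructions

### 3.1 Known facts

Let $\omega_t$ be the planar Brownian loop with generator $\Delta$ and duration $t$, rooted at $0$. We identify it with its range and write $K_t$ for its convex hull. The law of $\omega_t$ is rotation invariant and equals that of $\sqrt t\,\omega_1$. For every open set $\Omega$, see [19],
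$$4\pi t\,p_\Omega(x,x;t)=\mathbb P(x+\omega_t\subset\Omega).\tag{3.1}$$
The loop crosses a line at distance $y$ from $0$ with probability $e^{-y^2/t}$. Hence $\operatorname{diam}\omega_1$ has Gaussian tails. Moreover,
$$\mathbb E|\partial K_t|=\pi^{3/2}\sqrt t,\qquad\mathbb E|K_t|=\frac{2\pi t}{3}.\tag{3.2}$$
The first identity follows from Cauchy's perimeter formula. The second is due to Goldman [9], who states it as $\pi/3$ for the standard bridge of duration one.

### 3.2 The edges of the hull

Let $\omega=\omega_1$ and $K=K_1$. The extreme points of $K$ lie on $\omega$. The components of $\partial K\setminus\omega$ are therefore open segments with endpoints on $\omega$, and we call them *edges*. The next lemma is a continuous version of a formula of Baxter [2].

**Lemma 3.1.** (a) *Almost surely, no supporting line of $K$ contains three points of $\omega$, and $\sum_e|e|=|\partial K|$, where $e$ runs over the edges. In particular, distinct edges have distinct oriented directions.*

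(b) *For every Borel function $f\ge0$, $\ \mathbb E\sum_ef(|e|)=\int_0^\infty f(s)\Lambda(s)\,ds$.*

*Proof.* Suppose that a supporting line contains three points of $\omega$. Then there are three disjoint rational time intervals whose images have disjoint convex hulls, all supported by this line from the same side. Choose one interval that does not contain the root, and condition on its increments and on the other two pieces. Those two pieces have only two outer common tangents, while the position of the chosen piece has a density. So the event has probability zero.

Let $K^N$ be the hull of the points $\omega(i/N)$, $i\in\mathbb Z/N\mathbb Z$. The segment from $\omega(i/N)$ to $\omega((i+k)/N)$ is a counterclockwise side of $K^N$ exactly when both polygonal arcs joining these points lie to its left. Permuting the increments cyclically within each arc preserves the law and the segment. Almost surely, exactly one of these $k(N-k)$ permutations places both arcs on the left, namely the one that starts each arc at its rightmost vertex. Therefore
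$$\mathbb E\sum_{\text{sides of }K^N}f(|e|)=\sum_{k=1}^{N-1}\frac{N}{k(N-k)}\,\mathbb Ef\big(|\omega(k/N)|\big).$$

Let $f$ be continuous with compact support in $(0,\infty)$, and let $N\to\infty$, so that $K^N\to K$. A nondegenerate limit of sides of $K^N$ is a segment in $\partial K$ with endpoints on $\omega$. By the first paragraph, it is an edge. Conversely, the midpoint of an edge has positive distance from $\omega$, so every edge is such a limit. It is the limit of only one side, since $K$ has interior points. The sums are $\lesssim|\partial K|$, and dominated convergence gives
$$\mathbb E\sum_ef(|e|)=\int_0^1\frac{\mathbb Ef(|\omega(u)|)}{u(1-u)}\,du.$$
Since $\mathbb P(|\omega(u)|>s)=\exp(-s^2/(4u(1-u)))$, this proves (b), and it also gives (1.2). Finally, (1.2) with $p=1$ and (3.2) yield $\mathbb E\sum_e|e|=\mathbb E|\partial K|$. This completes the proof of (a). ∎

## 4 Main contribution to the heat trace

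In Sections 4 and 5, $\Omega$ is a $C^1$ drum. Let $\omega\ni0$ be a compact connected set whose convex hull $K$ has interior points. We define
$$D(g)=n(g)-\mathbb 1\{g\omega\not\subset\Omega\},\qquad X[\omega]=\int D(g)\,dg.$$
If $g\omega$ meets $\Omega^c$, then it meets a component of $gK\setminus\Omega$. Hence
$$D\ge n-1\qquad\text{and}\qquad D\ge\#\{\text{components of }gK\setminus\Omega\text{ missing }g\omega\}\ge0.\tag{4.1}$$

**Proposition 4.1.** *For all $t>0$,*
$$4\pi t\,R(t)=\mathbb E\,X[\omega_t]-Y(t),\qquad\text{where}\quad 0\le Y(t)\le C\,t\,e^{-c(\operatorname{diam}\Omega)^2/t}$$
*with absolute constants $c,C>0$.*

*Proof.* By (3.1) and rotation invariance, $4\pi tZ(t)=\mathbb E\int\mathbb 1\{g\omega_t\subset\Omega\}\,dg$. We write
$$\mathbb 1\{g\omega_t\subset\Omega\}=\big(1-n+\mathbb 1\{\Omega\subset gK_t\}\big)+D-\mathbb 1\{\Omega\subset gK_t\}.$$
By Lemma 2.3 and (3.2), the first term contributes
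$$|\Omega|-\frac{\sqrt{\pi t}}2L+\frac{2\pi t}3(1-h),$$
which is $4\pi t$ times Kac's three terms. The last term defines $Y(t)$. Its integral over $g$ is at most $|K_t|$, and it vanishes unless $\operatorname{diam}\omega_t\ge\operatorname{diam}\Omega$. The Gaussian tail bound gives the estimate. ∎

## 5 The contribution of a single loop

### 5.1 The lower bound

**Proposition 5.1.** *Let $\operatorname{diam}\omega<\delta/2$. Suppose that there are $z\in\partial K$ and $b>0$ such that $K\cap B_{2b}(z)$ is a half-disc and $\omega\cap B_{2b}(z)=\emptyset$. Then*
$$X[\omega]\ge\frac{b\,\ell(b)}{9\pi}.$$

*Proof.* Let $l$ be a line transversal to $\partial\Omega$. A *short chord* is a component of $l\cap\Omega$ of length at most $b$. A *bump* is a boundary arc of length at most $b$ that meets $l$ exactly in its two endpoints. Together with its base on $l$, a bump encloses a Jordan region. The bump is *interior* if $\Omega$ lies on the side of the arc facing this region, and *exterior* otherwise. Let $C(l)$ be the number of short chords and $E(l)$ the number of exterior bumps.

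The base of an interior bump starts with a short chord, so there are at most $4C(l)$ interior bumps. The integrand in (2.2), with $r=b$, is at most the number of bumps contained in $\gamma_j[s,s+b]$. A given bump is contained in this arc for a set of $s$ of measure at most $b$. Therefore
$$\ell(b)\le\int\big(4C(l)+E(l)\big)\,dl.\tag{5.1}$$

We describe $g$ by the oriented line containing the flat side of the half-disc and by the position of $gz$ on it. The orientation determines on which side of $l$ the set $gK$ lies. A given short chord is contained in the flat side for a set of positions of length at least $2b$. Likewise, a bump on the same side as $gK$ is contained in the half-disc for a set of positions of length at least $2b$.

*Exterior bumps.* Suppose that the half-disc contains an exterior bump. The component of $gK\setminus\Omega$ containing this bump lies in the closed region enclosed by it, so it misses $g\omega$. Different exterior bumps give different components, because their regions are disjoint or strictly nested. By (4.1),
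$$X[\omega]\ge\frac{b}{\pi}\int E(l)\,dl.\tag{5.2}$$

*Short chords.* No boundary curve fits inside $gK$. Thus, if $a\ge1$, the $a$ arcs of $gK\cap\partial\Omega$ cut $gK$ into $a+1$ pieces. Of these, $a+1-n$ pieces $P_i$ lie in $\overline\Omega$. Call the components of $P_i\cap g\partial K$ the *doors* of $P_i$, and let $d_i$ be their number. Doors and arcs alternate along $\partial P_i$, so $\sum_id_i=a$ and
$$\sum_i(d_i-1)=n-1.$$
A short chord contained in the flat side is a door. Call it *good* if its piece has at least one other door. There are at most $2(n-1)\le2D$ good chords.

Fix a short chord. Suppose it fails to be good in one position with $gK$ above $l$ and in another with $gK$ below $l$. The interiors of the two pieces, together with the chord, then form a nonempty open and closed subset of $\Omega$. This set has diameter less than $\delta$, which is impossible. So for at least one orientation the chord is good in almost every position in which the flat side contains it. Hence
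$$X[\omega]\ge\frac{b}{2\pi}\int C(l)\,dl.\tag{5.3}$$
Inserting (5.2) and (5.3) into (5.1) gives $\ell(b)\le9\pi X[\omega]/b$. ∎

### 5.2 The upper bound

**Proposition 5.2.** *Let $d=\operatorname{diam}\omega$. Then*
$$X[\omega]\le Ld+\pi(h+1)(d+\operatorname{diam}\Omega)^2.\tag{5.4}$$
*If $d<\delta$, then for a grid of squares $Q$ of side $d$ and arbitrary unit vectors $v_Q$,*
$$X[\omega]\le d\sum_Q\int_{\partial\Omega\cap3Q}|\tau-v_Q|^2ds.\tag{5.5}$$

*Proof.* We have $|\partial K|\le\pi d$ and $n\le a+h+1$, and $D=0$ if $gK$ misses $\overline\Omega$. Together with (2.3), this gives (5.4).

Let $d<\delta$ and $g0\in Q$, so that $gK\subset3Q$. Let $w$ be the number of $v_Q$-wrong crossings. We claim that $D\le2w$. If $a=0$, then $gK$ lies in $\Omega$ or in its complement, and $D=0$. If $a\ge1$, then $n\le a$.

For almost every $g$, the function $y\mapsto v_Q\times y$ has a unique minimum $P$ and a unique maximum $P'$ on $gK$. Both are extreme points and thus lie on $g\omega$. On the counterclockwise arc from $P$ to $P'$ the wrong crossings are the exits. On the other arc they are the entrances. Since entrances and exits alternate, the total number $a$ of entrances is at most $w+1$.

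If $w\ge1$, this gives $D\le n\le2w$. If $w=0$, then $a=1$, with the entrance on the first arc and the exit on the second. In that case $P\notin\Omega$ and $n=1$, so $D=0$. This proves the claim, and (5.5) follows from (2.4). ∎

### 5.3 Asymptotics for small loops

Let $S$ be an oriented segment of small length $b$, and let $N=\#(gS\cap\partial\Omega)$. If $N\ge2$, the intersection points lie on a short boundary arc, and $gS$ is parallel or antiparallel to $\tau$ at some point of this arc. We put $M_S(g)=\lfloor N/2\rfloor$ in the parallel case and $M_S(g)=0$ in all other cases.

**Lemma 5.3.** *As $b\to0$, $\ \int M_S\,dg\sim b\,\ell(b)/2\pi$.*

*Proof.* Describe $g$ by the oriented line $\vec l$ containing $gS$ and by the initial point $z$ of $gS$. Let $m_b(\vec l,s)$ be the integrand in (2.2), with $r=b$, if $\vec l$ points in the direction of the arc. Let it be $0$ otherwise. By (2.2), $\iint m_b\,ds\,d\vec l=b\,\ell(b)$.

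Near any point where $m_{2b}$ or $M_S$ is nonzero, the boundary is a graph over $\vec l$ whose slope is uniformly $o(1)$. The orthogonal projection $s\mapsto z(s)$ onto $\vec l$ is thus injective on the set of such points. Its derivative lies in $[1/k,1]$, where $k=1+o(1)$. Comparing the corresponding arcs and segments, we find
$$m_b(\vec l,s)\le M_S(\vec l,z(s))\le m_{kb}(\vec l,s).$$
Hence $k^{-1}b\,\ell(b)\le2\pi\int M_S\,dg\le kb\,\ell(kb)$, and Lemma 2.1(c) concludes the proof. ∎

**Proposition 5.4.** *Let $\omega$ have the properties in Lemma 3.1(a). Then, as $r\to0$,*
$$X[r\omega]=\frac r{2\pi}\sum_e|e|\,\ell(r|e|)+o\big(r\ell(r)\big).$$

*Proof.* We suppress the map $y\mapsto g(ry)$ from the notation. Lengths such as $|e|$ refer to the unscaled hull, and constants may depend on $\Omega$ and $\omega$. Apply Lemma 2.2 with $\rho=r\operatorname{diam}\omega$, so that $\sum_Q\mathcal E_Q\lesssim\ell(r)$.

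Let $g0\in Q$. We may assume that $3Q$ meets $\partial\Omega$, since otherwise $D=0$. Take $v_Q$ as the horizontal direction. For small $r$, the set $\Omega\cap3Q$ is the part of $3Q$ above the graph $I_Q$. On $I_Q$, the angle between $\tau$ and $v_Q$ is at most some $\varepsilon=\varepsilon(r)\to0$.

Let $\Gamma$ be the lower arc of $\partial K$, traversed from left to right. Every point of $K\setminus\Omega$ is joined to $\Gamma$ by a vertical segment in $K\setminus\Omega$. So the components of $K\setminus\Omega$ correspond bijectively to those of $\Gamma\setminus\Omega$.

Fix $\eta>0$ and a finite family $\mathcal F$ of edges such that the rest $B$ of $\partial K$ has length less than $\eta$. By Lemma 2.1(a), the edges outside $\mathcal F$ contribute $O(\eta\,r\ell(r))$ to the sum in the statement. For small $r$, at most one edge of $\mathcal F$ has direction within $\varepsilon$ of $v_Q$. Within $\mathcal F$, only this edge can have $M_e\ne0$ or carry a wrong crossing on $\Gamma$.

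*Lower bound.* Choose a closed segment $e'$ inside each open edge $e\in\mathcal F$, and suppose that $M_{e'}\neq0$. If an endpoint of $e'$ lies outside $\Omega$, then $e'$ meets at least $M_{e'}+1$ components of $\Gamma\setminus\Omega$. Otherwise $e'$ contains $M_{e'}$ such components. The corresponding components of $K\setminus\Omega$ lie within distance $O(\varepsilon r)$ of $e'$, so they miss the loop when $r$ is small.

In both cases (4.1) gives $D\ge\sum_{e\in\mathcal F}M_{e'}$. We integrate and use Lemma 5.3. Letting first $r\to0$, then $e'\to e$ by Lemma 2.1(c), and finally $\eta\to0$, we obtain the required lower bound.

*Upper bound.* For $P^*\in\Gamma$, let $w(P^*)$ be the number of entrances on $\Gamma$ to the left of $P^*$ plus the number of exits to its right. This is the number of components of $\Gamma\setminus\Omega$ that do not contain $P^*$. Hence
$$D\le w(P^*)\qquad\text{whenever }P^*\in\Gamma\cap\omega.$$
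If $P$ is the lowest point of $\Gamma$, then $w(P)$ counts the wrong crossings on $\Gamma$. Let $w_B$ be the number of wrong crossings on $B$. Then
$$D\le w_B+\sum_{e\in\mathcal F}M_e,\tag{5.6}$$
unless some $e\in\mathcal F$ on $\Gamma$ carries an odd number of crossings and most of them are wrong.

Consider this exceptional case. By symmetry, assume that $e$ lies to the left of $P$. Then its left endpoint $P_1$ is outside $\Omega$ and its right endpoint $P_2$ is inside. The edge carries exactly $M_e$ exits. Choosing $P^*=P_1$, we see that (5.6) holds after adding the number of crossings on the arc from $P_2$ to $P$.

The edge $e$ descends and passes from below the graph to above it. So the graph descends more steeply on average over $e$. By the Cauchy–Schwarz inequality, the angle between $e$ and $v_Q$ is at most
$$\beta=C\big(\mathcal E_Q/(r|e|)\big)^{1/2}.$$
On the arc from $P_2$ to $P$, the direction $\sigma$ lies between that of $e$ and $v_Q$. The additional crossings therefore have $\sigma$ within angle $\beta$ of $v_Q$. They also lie on the set $B_e$ of points of $\partial K\setminus\bar e$ whose direction is within $\varepsilon$ of that of $e$. By Lemma 3.1(a), $|B_e|\to0$ as $r\to0$. By (2.3), the number of these crossings has integral over $\{g0\in Q\}$ at most
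$$C\,r|B_e|\int_{I_Q}\beta\big(\beta+|\tau-v_Q|\big)\,ds\le C\,r|B_e|\big(\rho\beta^2+\mathcal E_Q\big)\le C_e\,r|B_e|\,\mathcal E_Q.$$
Summed over $Q$ and $e\in\mathcal F$, this is $o(r\ell(r))$.

By (2.4), $w_B$ has integral $O(\eta\,r\ell(r))$. Lemma 5.3 evaluates the remaining terms in (5.6). Letting $r\to0$ and then $\eta\to0$ finishes the proof. ∎

## 6 Proof of the main theorems

Throughout, $r=\sqrt t$, $\omega=\omega_1$ and $d=\operatorname{diam}\omega$.

*Proof of Theorem 1.2(b).* By Section 2.1, it suffices to treat $C^1$ drums. The hull of $\omega$ almost surely has an edge. So there are absolute constants $A,b>0$ such that, with positive probability, $d\le A$ and some disc $B_{2b}(z)$ with $z\in\partial K$ misses $\omega$ and meets $K$ in a half-disc. If $Ar<\delta/2$, Proposition 5.1 and Lemma 2.1(a) give
$$\mathbb EX[r\omega]\gtrsim r\,\ell(br)\gtrsim r\,\ell(r).$$
By Lemma 2.1(b), $r\ell(r)\gtrsim r^3/\operatorname{diam}\Omega$. Thus the term $Y(t)$ in Proposition 4.1 is absorbed when $t\le c\delta^2$. ∎

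*Proof of Theorem 1.2(c).* Let $X_\varrho$ be the functional associated with $\Omega_\varrho$. We may assume that $\rho_0<\delta$ in Lemma 2.2. We claim that, for small $r$,
$$\limsup_{\varrho\to1}X_\varrho[r\omega]\le C_\Omega(1+d)^3\,r\ell(r).\tag{6.1}$$
If $rd<\rho_0$, apply (5.5) to $\Omega_\varrho$ with the vectors $v_Q$ of Lemma 2.2 for $\Omega$ and $\rho=rd$. The boundary parametrizations converge uniformly and their derivatives converge in $L^1$. So the limit superior is at most $rd\sum_Q\mathcal E_Q\lesssim rd\,\ell(rd)$, and Lemma 2.1(a) gives (6.1). If $rd\ge\rho_0$, then (5.4) gives the bound $C_\Omega(rd)^3$, and Lemma 2.1(b) gives (6.1).

The bound (5.4) is an integrable majorant, uniformly in $\varrho$. By Proposition 4.1 and Fatou's lemma,
$$4\pi tR(t)\le\limsup_{\varrho\to1}\mathbb EX_\varrho[r\omega]\lesssim_\Omega r\ell(r).\qquad∎$$

*Proof of Theorem 1.2(a).* Let $q(x,t)=\mathbb P(x+\omega_t\not\subset\Omega)$. By (3.1),
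$$H(t):=|\Omega|-4\pi tZ(t)=\int_\Omega q(x,t)\,dx.$$

Suppose first that $L<\infty$. Part (b) gives $\limsup H(t)/\sqrt t\le\frac{\sqrt\pi}2L$. For the opposite inequality, we integrate only over the collars $\phi_j(\{\varrho_0<|z|<1\})$. These are disjoint subsets of $\Omega$ when $\varrho_0$ is close to $1$. Put $z=(1-y\sqrt t)\zeta$ with $\zeta\in\mathbb T$ and $y>0$.

For almost every $\zeta$, the rescaled curve $(\gamma_j-\phi_j(z))/\sqrt t$ contains arcs converging locally uniformly to a line at distance $y|\phi_j'(\zeta)|$ from $0$. A loop with points strictly on both sides of this line meets these arcs for small $t$. Hence $\liminf_{t\to0}q(\phi_j(z),t)\ge e^{-y^2|\phi_j'(\zeta)|^2}$, and Fatou's lemma gives
$$\liminf_{t\to0}\frac{H(t)}{\sqrt t}\ge\sum_j\int_{\mathbb T}\int_0^\infty e^{-y^2|\phi_j'|^2}|\phi_j'|^2\,dy\,|d\zeta|=\frac{\sqrt\pi}2L.$$

It remains to show that $\liminf H(t)/\sqrt t<\infty$ implies $L<\infty$. Let $V(r)$ be the area of $\{x\in\Omega:\operatorname{dist}(x,\partial\Omega)<r\}$. If $x$ belongs to this set and $r\le\delta/4$, then some $C_j$ crosses the annulus $r\le|y-x|\le2r$. With a fixed positive probability, $x+\omega_t$ separates the two boundary circles of the annulus. Thus $H(t)\gtrsim V(r)$, and $V(r)\lesssim r$ along a sequence $r\to0$.

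Fix $j$, and let $P_r$ be the union of $C_j$ and all closed squares of a grid of side $r/3$ that meet $C_j$. For small $r$, each grid side on $\partial P_r$ belongs to a square contained in the layer just defined. So $|\partial P_r|\lesssim V(r)/r\lesssim1$ along the sequence.

The component of the complement of $P_r$ that contains $\phi_j(0)$ is simply connected. By Carathéodory's kernel theorem, its normalized Riemann map converges locally uniformly to $\phi_j$. By subharmonicity, the image of $\varrho\mathbb T$ under this map has length at most $\varrho^{-1}|\partial P_r|$. Letting $r\to0$ and then $\varrho\to1$ shows that $L_j<\infty$. ∎

*Proof of Theorem 1.5.* The argument for (6.1), applied to $\Omega$ itself, gives $X[r\omega]\lesssim(1+d)^3r\ell(r)$. The same bound holds for $r\sum_e|e|\ell(r|e|)$. By Proposition 5.4, dominated convergence and Lemma 3.1(b),
$$\mathbb EX[r\omega]=\frac r{2\pi}\int_0^\infty\ell(rs)\,s\,\Lambda(s)\,ds+o\big(r\ell(r)\big).$$
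The main term is $\asymp r\ell(r)$ by Lemma 2.1(a), and $Y(t)=o(r\ell(r))$. Proposition 4.1 now gives the first assertion.

If $\tau\in H^1$, we use Lemma 2.1(c), the bound $\ell(r)\lesssim r^2$, and $\int s^3\Lambda\,ds=\frac34\pi^{3/2}$. The resulting constant is
$$\frac1{8\pi^2}\cdot\frac1{24}\cdot\frac{3\pi^{3/2}}4=\frac1{256\sqrt\pi}.\qquad∎$$

*Proof of Corollary 1.7.* Combine Theorem 1.2(b), (c) with Lemma 2.1(a). For (iii), note that by (2.1) the integral $\int_0^1\ell(r)r^{-2}dr$ is finite exactly when $\sum_{j,k}|k|\,|\hat\tau_j(k)|^2<\infty$. ∎

*Proof of Corollary 1.9.* The two drums have the same heat trace. Its leading term determines the area, and Theorem 1.2(a) then determines the perimeter. Consequently
$$R_\Omega(t)=R_{\Omega_0}(t)+\frac{h-h_0}6.$$
The left-hand side is positive for small $t$, and $R_{\Omega_0}(t)=O(\sqrt t)$. Hence $h\ge h_0$. If equality holds, Corollary 1.7(ii) gives $\kappa\in L^2$. If the boundary curves are also simple and disjoint, then $\Omega$ is a $C^1$ drum, and Theorem 1.5 applies to both drums. ∎

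*Proof of Corollary 1.10.* A closed curve of length $2\pi$ and turning number one with $\kappa\in L^2$ is described, up to a rigid motion, by the function $u=\kappa-1$. This function has mean zero and satisfies
$$\int_0^{2\pi}\exp\Big(is+i\int_0^su\Big)ds=0,\qquad\int\kappa^2ds=2\pi+\|u\|_2^2.$$
The closing condition and the enclosed signed area $A$ are analytic in $u\in L^2$. Let $W$ be the space of real functions with $\hat w(0)=\hat w(\pm1)=0$. By the implicit function theorem, the closed curves near the circle are given by $u=w+O(\|w\|^2)$ with $w\in W$, where the correction lies in the modes $\pm1$. The second variation of the area at the circle gives
$$\pi-A=\mathcal Q(w)+O(\|w\|^3),\qquad\mathcal Q(w)=\pi\sum_{|k|\ge2}\frac{|\hat w(k)|^2}{k^2-1}.$$

For small $\varepsilon>0$, identify the closed curves with $\|u\|_2=\varepsilon$ with the unit sphere of $W$ by radial projection. As $\varepsilon\to0$, the function $\varepsilon^{-2}(\pi-A)$ converges to $\mathcal Q$ uniformly on this sphere, together with two derivatives. After a shift of $s$ we may assume that $\hat w(2)$ is real and nonnegative. Under this normalization,
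$$\mathcal Q(w_0)-\mathcal Q(w)\gtrsim\|w-w_0\|^2,\qquad w_0=\pi^{-1/2}\cos2s.$$
So for small $\varepsilon$ the function $\varepsilon^{-2}(\pi-A)$ is uniformly concave in a chart near $w_0$ and smaller outside it. Hence $A$ has exactly one minimizer up to congruence. This curve is $C^1$-close to the circle and bounds a domain $\Omega^\varepsilon$. The value of $\int\kappa^2$ shows that these domains are non-circular and pairwise non-similar.

Let $\Omega$ be a bounded simply connected domain isospectral to $\Omega^\varepsilon$. By Corollary 1.9, its boundary curve has length $2\pi$, signed area $|\Omega^\varepsilon|=\pi-O(\varepsilon^2)$, and $\kappa\in L^2$. Theorem 1.2(b) for $\Omega$ and Theorem 1.5 for $\Omega^\varepsilon$ show that $\int\kappa^2$ is bounded by an absolute constant.

Modulo translations, such curves form a precompact set in $C^1$. By the equality case of the isoperimetric inequality, every limit as $\varepsilon\to0$ is the unit circle traversed once. For small $\varepsilon$, the boundary curve of $\Omega$ is therefore simple and has turning number one. Corollary 1.9 now gives $\|u\|_2=\varepsilon$. Since $|\Omega|=|\Omega^\varepsilon|$, the curve is the minimizer, and $\Omega$ is congruent to $\Omega^\varepsilon$. ∎
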